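# Optimal dimension dependence of the Dikin walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dikin walk with the Lee–Sidford metric was recently shown to mix in $\widetilde O(d^2)$ steps on every $d$-dimensional polytope. Laddha, Lee and Vempala had raised the possibility that its true mixing time is nearly linear. We prove that it is $\widetilde\Theta(d^2)$: on a polytope with $4d-2$ facets, the walk needs $\Omega(d^2/\log^2 d)$ steps from a warm start, whatever the step size and the accept–reject rule. On general convex bodies, we show that the optimal warm-start bound is $\widetilde\Theta(d^2\nu)$ for an arbitrary $\nu$-self-concordant barrier. For the best affine-equivariant choice of barrier, with steps of the usual size, it is $\widetilde\Theta(d^2)$. The lower bounds rest on reversibility and never evaluate an acceptance probability.

## 1 Introduction

Drawing a random point from a convex body is the basic step in randomized volume computation and in many constrained inference problems. When the body has an explicit description, a natural method is the Dikin walk of Kannan and Narayanan (2012). It takes its local geometry from interior-point methods, is affine invariant, and needs no preliminary rounding. Its mixing time is the sampling counterpart of an interior-point iteration count.

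Formally, the task is to sample from $\pi(x)\propto e^{-\langle\theta,x\rangle}$ on a convex body $K\subset\mathbb R^d$. For a polytope with $m$ inequalities, the walk built on the logarithmic barrier mixes in $O(md)$ steps from a warm start. Chen, Dwivedi, Wainwright and Yu (2018) reweighted the inequalities, obtained $\widetilde O(d^{5/2})$, and conjectured $\widetilde O(d^2)$. Laddha, Lee and Vempala (2020) proposed a proof for the Lee–Sidford metric, but it had a gap. Kook (2026) reached $\widetilde O(d^{9/4})$. The quadratic bound was then proved by Chen and Kook (2026) and by Lu (2026); the former also report concurrent work of Song and Zhang.

Lower bounds have not kept pace. Repeating one facet of a cube many times slows down the logarithmic barrier, but the Lee–Sidford weights are designed to neutralize such repetitions. Laddha, Lee and Vempala knew of no example on which their walk is superlinear, and they asked for the fastest possible rate of a Dikin walk. We study their question in the following form:

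> Is the quadratic rate optimal for the Lee–Sidford Dikin walk, and can another barrier improve on it?

We show that the quadratic rate is optimal. The obstruction is a cube with some of its edges very slightly shaved off. The shaving barely changes the target, but it makes the walk slower than the linear rate by another factor of nearly $d$.

**Related work.** For a general $\nu$-self-concordant barrier, Narayanan (2016) proved a bound of order $d^3\nu^2$. Chen and Kook (2026) prove $\widetilde O(d\bar\nu)$ for strongly self-concordant barriers, where the symmetry parameter $\bar\nu$ can be as large as $\nu^2$. Their theorem gives $\widetilde O(d^2\nu^2)$ for a general barrier after rescaling. With the canonical barrier, it gives $\widetilde O(d^3)$ for a general convex body.

Other algorithms can be faster. Gu, Shi, Tian and Yang (2026) sample a polytope in $\widetilde O(m)$ iterations, nearly matching the Poincaré constant of the logarithmic barrier metric. Our lower bounds concern Dikin walks, not all samplers.

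Our method is related to the analysis of the Metropolis-adjusted Langevin algorithm by Chewi, Lu, Ahn, Cheng, Le Gouic and Rigollet (2021). They use the fact that the Metropolis filter projects a proposal onto the reversible kernels (Billera and Diaconis, 2001). Rejections can then be bounded from above by exhibiting one nearby reversible kernel. Like them, we obtain a hard instance by slightly perturbing an easy product distribution.

**Our contributions.** We prove three results, all from a warm start.

1. The Lee–Sidford walk needs $\Omega(d^2/\log^2d)$ steps on a polytope with $4d-2$ facets (Theorem 7). The theorem also covers the Lewis-weight, Vaidya and approximate John walks. The recent upper bounds are therefore tight up to logarithms.
2. Every $\nu$-self-concordant barrier gives mixing in $\widetilde O(d^2\nu)$ steps, and this is optimal (Theorems 2 and 8).
3. The canonical barrier gives mixing in $\widetilde O(d^2)$ steps on every convex body. With steps of the usual size, no affine-equivariant barrier does better, and no metric at all does better than $d^{3/2}$ (Corollary 3 and Theorem 9).

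For the lower bounds, we use the fact that a reversible chain must lower a test function as often as it raises it. This lets us treat metrics that are only defined implicitly, and all step sizes, in a single calculation.

**Notation.** We write $|\cdot|$ for the Euclidean norm and identify measures with their densities. The symbols $\lesssim$ and $\gtrsim$ hide absolute constants, and tildes hide logarithmic factors. In all lower bounds, $d$ exceeds an absolute constant.

## 2 Preliminaries

### 2.1 Assumptions

The set $K\subset\mathbb R^d$ is bounded, open and convex, and $\pi\propto e^{-\langle\theta,\cdot\rangle}\mathbf 1_K$. A *metric* is a measurable map $g$ from $K$ to the positive definite matrices. We write $\|u\|_x^2=u^\top g(x)u$.

A *$\nu$-self-concordant barrier* is a $C^3$ function $\phi$ on $K$, tending to $+\infty$ at the boundary, whose Hessian $g=\nabla^2\phi$ is a metric satisfying
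$$\|g^{-1/2}\,Dg[u]\,g^{-1/2}\|_{\rm op}\le2\|u\|_x,\qquad \nabla\phi^\top g^{-1}\nabla\phi\le\nu .$$
We use three standard facts (Nesterov, 2018, Chapter 5). First, $\nu\ge1$. Second, if $r=\|y-x\|_x<1$, then
$$y\in K\quad\text{and}\quad(1-r)^2g(x)\preceq g(y)\preceq(1-r)^{-2}g(x).\tag{1}$$
Third,
$$\langle\nabla\phi(x),y-x\rangle\le\nu\qquad\text{for all }x,y\in K.\tag{2}$$

Let $\sigma\ge1$ be the smallest number such that
$$\|g^{-1/2}\,Dg[u]\,g^{-1/2}\|_{\rm F}\le2\sigma\|u\|_x\qquad\text{for all }x\text{ and }u.$$
We always have $\sigma\le\sqrt d$. The case $\sigma=1$ is called *strong self-concordance*.

For a polytope $\{x:\langle a_j,x\rangle<b_j,\ j\le m\}$, let $s_j=b_j-\langle a_j,x\rangle$ be the slacks, and let $A_x$ be the matrix with rows $a_j^\top/s_j$. For $p\ge2$, the *$\ell_p$ Lewis weights* are the unique positive numbers $w_j$ such that $w_j$ is the $j$-th leverage score of $W^{1/2-1/p}A_x$, where $W=\operatorname{diag}(w)$. In particular, $w_j\le1$. The *Lee–Sidford metric* is a constant multiple of $A_x^\top W^{1-2/p}A_x$ with $p=2(1+\log m)$ (Lee and Sidford, 2019).

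### 2.2 The Dikin walk

Fix a step size $h>0$. From the state $x$, the walk does the following.

1. *Proposal step.* Draw $\zeta\sim\mathcal N(0,g(x)^{-1})$ and set $y=x+\sqrt h\,\zeta$. Call the density of this proposal $Q(x,y)$.
2. *Accept–reject step.* If $y\in K$, move to $y$ with probability $1\wedge\frac{\pi(y)Q(y,x)}{\pi(x)Q(x,y)}$. Otherwise stay at $x$.

The *lazy* walk skips each step with probability $1/2$. The usual range of step sizes is $h\le1/d$, in which the proposal has local norm $O(1)$.

Two of our lower bounds apply to a much wider class. A *line chain* for $g$ is any $\pi$-reversible chain that draws $\zeta\sim\mathcal N(0,g(x)^{-1})$ and moves to $x+\ell\zeta$, where the law of $\ell\in\mathbb R$ may depend arbitrarily on $(x,\zeta)$. This includes the Dikin walk with any step size, its version with uniform proposals in an ellipsoid, randomized step sizes, and any other reversible accept–reject rule. Multiplying $g$ by a constant does not change the class.

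An initial law $\mu_0$ is *$M_0$-warm* if $\mu_0\le M_0\pi$. For a discrepancy $\mathsf d$, let $\tau_{\rm mix}(\varepsilon,\mu_0;\mathsf d)$ be the first $n$ with $\mathsf d(\mu_n,\pi)\le\varepsilon$. We state lower bounds for
$$\tau_*=\sup\{\tau_{\rm mix}(1/10,\mu_0;\mathrm{TV}):\mu_0\text{ is }5\text{-warm}\}.$$
The Dirichlet form of a reversible kernel $T$ is $\mathcal E(f)=\frac12\mathbb E(f(Y)-f(X))^2$, where $X\sim\pi$ and $Y\sim T(X,\cdot)$.

## 3 The case of the cube

The simplest example already shows where one factor of $d$ comes from. Its proof is in Appendix C.

**Theorem 1.** *For the uniform distribution on $(-1,1)^d$ and the logarithmic barrier, every line chain has $\tau_*\gtrsim d$.*

A centered proposal raises $|x|^2$ by about $hd$ on average, with fluctuations of order $\sqrt{hd}$. A reversible chain must lower $|x|^2$ as often as it raises it. This forces $h\lesssim1/d$, and then each coordinate needs order $d$ steps to cross the cube.

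This argument uses only rough bounds on the proposal covariance, so it survives perturbations of the metric. It gives only a linear bound, because the metric of the cube has no unusually short direction. In Section 5 we create such a direction while leaving the cube almost unchanged.

## 4 Upper bound

**Theorem 2.** *Let $\phi$ be a $\nu$-self-concordant barrier on $K$, let $0<\varepsilon\le1/2$, and let $\mu_0$ be $M_0$-warm. Put $k=\lceil C_0\log(d\nu M_0/\varepsilon)\rceil$ for a large absolute constant $C_0$. The lazy Dikin walk with step size $h=1/(300\sigma^2dk^3)$ satisfies*
$$\tau_{\rm mix}(\varepsilon,\mu_0;\mathsf d)\lesssim\sigma^2d\,\nu\,k^3\log\frac{M_0}{\varepsilon},\qquad\mathsf d\in\{\mathrm{TV},\sqrt{\mathrm{KL}},\sqrt{\chi^2}\}.$$

The *canonical barrier* of a proper convex cone in $\mathbb R^{d+1}$ is the convex solution of $\det\nabla^2F=e^{2F}$ that blows up at the boundary. It is a $(d+1)$-self-concordant barrier and is strongly self-concordant (Hildebrand, 2014; see also Laddha, Lee and Vempala, 2020, Section 1). Both properties pass to affine slices, so the cone over $K$ yields a barrier on $K$.

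This construction is *affine-equivariant*: an affine bijection between two bodies carries one barrier to the other, up to an additive constant.

**Corollary 3.** *From a warm start, the Dikin walk mixes in $\widetilde O(d^2\nu)$ steps with any $\nu$-self-concordant barrier. With the canonical barrier, it mixes in $\widetilde O(d^2)$ steps on every convex body.*

These are bounds on the number of steps. We make no claim about the cost of evaluating the canonical barrier.

Before outlining the proof, we recall the projection characterization. Write $J(x,y)=\pi(x)Q(x,y)$ for the proposal flux, extended by zero for $x\notin K$, and put $J^\top(x,y)=J(y,x)$.

**Lemma 4.** *The flux of accepted moves is $J\wedge J^\top$. The stationary rejection probability equals*
$$\min_{\bar J\ \rm symmetric}\|J-\bar J\|_{L^1}\;=\;\max_{F\ \rm antisymmetric,\ |F|\le1}\iint FJ .$$

*Proof.* The first claim is the definition of the filter. The rejection probability is therefore $\iint(J-J^\top)_+=\frac12\|J-J^\top\|_{L^1}$. The minimum is at least this number by the triangle inequality, with equality at $\bar J=J\wedge J^\top$. For antisymmetric $F$ we have $\iint FJ=\frac12\iint F(J-J^\top)$, which gives the maximum. ∎

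As in Chewi et al. (2021), we control rejections through high moments under $\pi$, outside a set of small measure. We pass from $J$ to $J^\top$ by sliding the point at which the metric is evaluated along the proposed segment. Chen and Kook (2026) already obtain acceptance control of this kind at the same order of step size. We include a proof for completeness.

The improvement from $\bar\nu$ to $\nu$ comes from the next step. A conductance argument depends on the largest value of the metric along a chord, and this is what produces $\bar\nu$. A Poincaré inequality depends only on the integral of the metric, which (2) controls by $\nu$.

**Proposition 5.** *Let $\phi$ be a $\nu$-self-concordant barrier and $0<\delta\le1/10$. Let $f$ be bounded and continuous on $K$, and let $H\ge0$ be bounded and lower semicontinuous. Suppose that*
$$|f(x)-f(y)|\le H(x)+H(y)\qquad\text{whenever }\|y-x\|_x\le\delta .\tag{3}$$
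*Then $\operatorname{Var}_\pi f\lesssim\nu\delta^{-2}\int H^2\,d\pi$.*

Condition (3) is a fixed-scale version of the metric gradient of Hajłasz (1996). It follows from the overlap of nearby transition kernels. The proofs are in Appendix A.

## 5 Lower bound

Take $F(x,y)=\operatorname{sign}(S(y)-S(x))$ in Lemma 4, for any function $S$. The acceptance probability is then at most twice the probability that the proposal fails to increase $S$. We need the following weighted form of this certificate.

**Lemma 6.** *For every reversible kernel, every $f\in L^2(\pi)$ and every measurable $S$,*
$$\mathcal E(f)\le\mathbb E\big[(f(Y)-f(X))^2\,\mathbf 1\{S(Y)\le S(X)\}\big].$$

*Proof.* The pair $(X,Y)$ is exchangeable, and $\mathbf 1\{S(Y)\le S(X)\}+\mathbf 1\{S(X)\le S(Y)\}\ge1$. ∎

We now describe the hard polytope. Fix $p\ge2$ and put $\eta=1/(100p)$. Write points as $x=(t,y)\in\mathbb R\times\mathbb R^{d-1}$, and define
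$$K_p=\Big\{|t|<1,\quad|y_i|<1,\quad y_i\pm\eta t<1+\eta\big(1-\tfrac1d\big)\quad\text{for }1\le i\le d-1\Big\}.\tag{4}$$
Each of these $4d-2$ inequalities defines a facet.

The oblique facets cut the cube only where $|t|>1-1/d$, so $t$ is almost uniform under the target. However, at a typical point, a constant fraction of the oblique facets have constant Lewis weight. Together they shrink the proposal variance of $t$ by a factor of order $\eta^2d$.

**Theorem 7.** *Let $g$ be any metric on $K_p$ such that*
$$A_x^\top WA_x\preceq g(x)\preceq\kappa\,A_x^\top A_x\qquad\text{for all }x,\tag{5}$$
*where $W$ contains the $\ell_p$ Lewis weights at $x$ and $\kappa\ge1$. For the uniform target, every line chain for $g$ has*
$$\tau_*\gtrsim\frac{d^2}{p^2\kappa^2}.$$

After rescaling by a constant, (5) holds in each of the following cases.

- The Lee–Sidford metric and the Lewis-weight metric $A_x^\top WA_x$ satisfy it with $\kappa=1$. With $p\asymp\log m$, this gives $\tau_*\gtrsim d^2/\log^2d$.
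- The Hessian of the Lee–Sidford barrier satisfies it with $\kappa=1+p$, since it lies between $A_x^\top WA_x$ and $(1+p)A_x^\top WA_x$ (Lee and Sidford, 2019, Lemma 31).
- The logarithmic, Vaidya and approximate John metrics satisfy it with $p=2$ and $\kappa=O(1)$, since their weights lie between $d/(2m)$ and $2$. This gives $\tau_*\gtrsim d^2$.

The next two theorems match the two parts of Corollary 3. The first uses a cylinder, as does the lower bound for hit-and-run of Lovász and Vempala (2006).

**Theorem 8.** *For $\nu\ge2$, equip the cylinder $\{|t|<1,\ |y|<1\}\subset\mathbb R\times\mathbb R^{d-1}$ with the $\nu$-self-concordant barrier*
$$-(\nu-1)\log(1-t^2)-\log(1-|y|^2).$$
*For the uniform target, every line chain has $\tau_*\gtrsim d^2\nu$.*

**Theorem 9.** *Let $K$ be the Euclidean unit ball.*

*(a) For every rotation-invariant self-concordant barrier, there is a $\theta$ such that the Dikin walk has $\tau_*\gtrsim d^2$ for all $h\le1/(16\log d)$.*

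*(b) Let $g$ be any metric whose ellipsoids $\{y:\|y-x\|_x<1\}$ lie in $K$. For the uniform target, the Dikin walk has $\tau_*\gtrsim d/\sqrt h$. In particular, $\tau_*\gtrsim d^{3/2}$ when $h\le1/d$.*

Both parts also hold for the lazy walk. Every affine-equivariant barrier is rotation-invariant on the ball, so part (a) covers the universal, entropic and canonical barriers. The proofs are in Appendix B.

## 6 Conclusion

The quadratic rate is the correct one for the weighted Dikin walks on polytopes, and for the best affine-equivariant barrier on general convex bodies. Apart from logarithmic factors, we leave two questions open.

**Arbitrary metrics.** If any field of inscribed ellipsoids is allowed and $h\le1/d$, we only show that the optimal worst-case rate lies between $d^{3/2}$ and $\widetilde O(d^2)$. We also do not know whether rotation invariance can be dropped from Theorem 9(a).

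**Weights that ignore small facets.** Theorem 7 exploits the fact that Lewis weights can be large on facets that remove almost no volume. It does not rule out a faster walk on polytopes with polynomially many facets, based on weights that detect this.

## Appendix A. Proof of the upper bound

### A.1 Overview of the proof

Replacing $(\phi,h)$ by $(\sigma^2\phi,\sigma^2h)$ leaves the walk unchanged. The new barrier is strongly self-concordant with parameter $\sigma^2\nu\le d\nu$. We therefore assume that $\sigma=1$ and $h=1/(300dk^3)$, with $k\ge2$.

Section A.2 bounds rejections outside a small set. Section A.3 deduces that nearby kernels overlap. Section A.4 proves Proposition 5, and Section A.5 combines these results.

### A.2 Rejections under the target

Call a proposal $y$ from $x$ *bad* if $\langle\theta,y-x\rangle\le0$ and its acceptance probability is less than $1/e$.

**Lemma 10.** *There is an open set $U$ with $\pi(U)\le21e^{-k}$ such that, from every $x\in K\setminus U$, the proposal is bad with probability at most $1/10$.*

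*Proof.* Let $\gamma_x$ be the density of $\mathcal N(0,g(x)^{-1})$, and put
$$\psi(x,\zeta)=\frac{d}{dt}\log\gamma_{x+t\zeta}(\zeta)\Big|_{t=0}.$$
Let $\Gamma$ be the tensor $D^3\phi(x)$ in coordinates where $g(x)=I$, and let $b_l=\sum_i\Gamma_{iil}$. In these coordinates, $\zeta$ is standard Gaussian and
$$\psi=\tfrac12\big(\langle b,\zeta\rangle-\Gamma[\zeta,\zeta,\zeta]\big).$$

Since $\sigma=1$, we have $\|\Gamma\|_{\rm F}^2\le4d$ and $|b|^2\le4d$. The Hermite polynomial $\Gamma[\zeta,\zeta,\zeta]-3\langle b,\zeta\rangle$ is orthogonal to linear functions and has second moment $6\|\Gamma\|_{\rm F}^2$. Hence $\mathbb E\psi^2=\frac32\|\Gamma\|_{\rm F}^2+|b|^2\le10d$. Gaussian hypercontractivity for cubic polynomials gives
$$\|\psi(x,\cdot)\|_{L^k(\gamma_x)}\le k^{3/2}\sqrt{10d}\qquad\text{for every }x.\tag{6}$$

Let $D$ be the set of pairs $(x,\zeta)$ with $x\in K$, $\langle\theta,\zeta\rangle\le0$ and $\sqrt h\|\zeta\|_x\le1/2$. On $D$, the points $x_t=x+t\zeta$ with $0\le t\le\sqrt h$ lie in $K$ and satisfy $\pi(x_t)\ge\pi(x)$. The acceptance probability is thus at least $1\wedge R$, where $R=\gamma_{x+\sqrt h\zeta}(\zeta)/\gamma_x(\zeta)$. Differentiating $\gamma_{x_t}(\zeta)^{1/k}$ in $t$ gives
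$$\big(\pi(x)\gamma_x(\zeta)\big)^{1/k}(1-R^{1/k})_+\le\frac1k\int_0^{\sqrt h}|\psi(x_t,\zeta)|\,\big(\pi(x_t)\gamma_{x_t}(\zeta)\big)^{1/k}dt .$$

For each $t$, the map $(x,\zeta)\mapsto(x_t,\zeta)$ preserves Lebesgue measure. Minkowski's inequality in $L^k(D)$ and (6) therefore yield
$$\big(\mathbb E[\mathbf 1_D(1-R^{1/k})_+^k]\big)^{1/k}\le\sqrt{10hdk},$$
where $x\sim\pi$ and $\zeta\sim\gamma_x$. If $R<1/e$, then $1-R^{1/k}\ge1/(2k)$. Hence
$$\mathbb P(D,\ R<1/e)\le(40hdk^3)^{k/2}\le e^{-k}.$$

By Markov's inequality, the conditional probability of this event given $x$ exceeds $1/20$ only on a set of measure at most $20e^{-k}$. Enclose that set in an open set $U$ of measure at most $21e^{-k}$. Finally, for every $x$, we have $\mathbb P(\sqrt h\|\zeta\|_x>1/2)\le4hd\le1/20$. ∎

### A.3 Overlap of the kernels

Let $T$ be the lazy kernel, and write $T_x=T(x,\cdot)$ and $Q_x=Q(x,\cdot)$. Put $\delta=\sqrt h/20$.

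**Lemma 11.** *If $x,y\in K\setminus U$ and $\|y-x\|_x\le\delta$, then $T_x\wedge T_y$ has mass at least $1/(8e)$.*

*Proof.* Choose coordinates with $g(x)=I$, and write $g(y)=I+M$. Integrating the Frobenius bound along $[x,y]$ and using (1) gives $\|M\|_{\rm F}\le2\delta/(1-\delta)^3\le3\delta$. Thus
$$2\,\mathrm{KL}(Q_x\|Q_y)=\operatorname{tr}M-\log\det(I+M)+\frac{\|y-x\|_y^2}{h}\le9\delta^2+\frac{2\delta^2}h\le\frac1{100}.$$
By Pinsker's inequality, $\|Q_x-Q_y\|_{\rm TV}\le1/20$.

Consider the set $\{z:\langle\theta,z\rangle\le\min(\langle\theta,x\rangle,\langle\theta,y\rangle)\}$. It has mass at least $1/2$ under one of $Q_x$ and $Q_y$. Remove the points that are bad from $x$ or from $y$. What remains has $(Q_x\wedge Q_y)$-mass at least $\frac12-\frac1{20}-\frac2{10}=\frac14$. On it, both $T_x$ and $T_y$ dominate $(Q_x\wedge Q_y)/(2e)$. ∎

### A.4 The Poincaré inequality

We first treat one-dimensional measures.

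**Lemma 12.** *Under the hypotheses of Proposition 5, let $\rho$ be a probability measure with log-affine density on a compact segment in $K$. Then $\operatorname{Var}_\rho f\le33^2\nu\delta^{-2}\int H^2d\rho$.*

*Proof.* Parametrize the segment affinely by $t\in[0,L]$, so that $\rho(t)\propto e^{-\lambda t}$ with $\lambda\ge0$. Regard $\phi$, $f$ and $H$ as functions of $t$. Put
$$r=\delta/2,\qquad\Lambda=\max(\lambda,1/L),\qquad w=\phi''+r^2\Lambda^2 .$$

*Step 1: a weighted inequality.* We claim that every Lipschitz function $F$ satisfies
$$\operatorname{Var}_\rho F\le16\nu\int\frac{(F')^2}{w}\,d\rho.\tag{7}$$
By (2),
$$\int_s^t\phi''\le\frac\nu s+\frac\nu{L-t}\qquad\text{for }0<s<t<L.$$
Let $t_0=1/(2\Lambda)\le L/2$. For $t>t_0$, we have $\rho([t,L])\le\rho(t)\min(L-t,1/\Lambda)$ and $\int_{t_0}^t1/\rho\le1/(\Lambda\rho(t))$. Since $\rho$ is nonincreasing,
$$\rho([t,L])\int_{t_0}^t\frac w\rho\le3\nu+r^2\le4\nu .$$
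On $[0,t_0]$, the density varies by a factor of at most $e^{1/2}$. So for $t<t_0$,
$$\rho([0,t])\int_t^{t_0}\frac w\rho\le e^{1/2}\,t\Big(\frac\nu t+\frac\nu{L-t_0}+r^2\Lambda^2t_0\Big)\le4\nu .$$
The Hardy inequality of Muckenhoupt (1972) states that if these products are all at most $B$, then $\int(F-F(t_0))^2d\rho\le4B\int(F')^2w^{-1}d\rho$. This proves (7).

*Step 2: smoothing.* Change variables to $u=\int_0^t\sqrt w$. The new variable ranges over an interval $I$ of length at least $r$.

Self-concordance says that $(\phi'')^{-1/2}$ is $1$-Lipschitz in $t$. Two points $x,y$ at $u$-distance at most $r$ therefore satisfy $\log(1+\|y-x\|_x)\le r$. Since $e^r-1\le\delta$, condition (3) applies to them.

The density of $\rho$ in the variable $u$ is $\rho/\sqrt w$. Its logarithmic derivative in $u$ has absolute value at most
$$\frac\lambda{\sqrt w}+\frac{|\phi'''|}{2w^{3/2}}\le\frac1r+1 .$$
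It therefore changes by a factor of at most $2$ over distance $r/2$.

Extend $f$ and $H$ beyond $I$ by reflection at the endpoints. For $|v|\le r/2$, the reflected shift $u\mapsto u+v$ is piecewise isometric, is at most two-to-one, and moves points by at most $r/2$. Hence $\|H(\cdot+v)\|\le2\|H\|$, where norms are in $L^2(\rho)$.

Set $F(u)=r^{-1}\int_{-r/2}^{r/2}f(u+v)\,dv$. Condition (3) gives
$$\|f-F\|\le3\|H\|,\qquad\Big\|\frac{dF}{du}\Big\|=\frac1r\big\|f(\cdot+\tfrac r2)-f(\cdot-\tfrac r2)\big\|\le\frac4r\|H\| .$$
The right side of (7) equals $16\nu\|dF/du\|^2$. Therefore
$$\sqrt{\operatorname{Var}_\rho f}\le(3+16\sqrt\nu/r)\|H\|\le33\sqrt\nu\,\|H\|/\delta.\qquad∎$$

*Proof of Proposition 5.* We use the localization theorem of Fradelizi and Guédon (2004) in the following form. Let $u,v$ be bounded upper semicontinuous functions on a compact convex set. Among log-concave probabilities $\rho$ on that set with $\int u\,d\rho\ge0$, the maximum of $\int v\,d\rho$ is attained at a point mass or at a log-affine measure on a segment.

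Let $\pi'$ be $\pi$ conditioned on a compact convex subset of $K$ of positive volume. Let $a$ be a median of $f$ under $\pi'$, and take
$$u=\mathbf 1\{f\le a\}-\tfrac12,\qquad v=(f-a)_+^2-4\cdot33^2\nu\delta^{-2}H^2 .$$
If $\rho(f\le a)\ge1/2$, then
$$\int(f-a)_+^2d\rho\le2\iint(f(x)-f(y))^2\,d\rho\,d\rho=4\operatorname{Var}_\rho f.$$
By Lemma 12, $\int v\,d\rho\le0$ for every extremal $\rho$. Thus $\int v\,d\pi'\le0$.

Apply the same argument to $-f$ and add the two bounds. This gives $\operatorname{Var}_{\pi'}f\lesssim\nu\delta^{-2}\int H^2d\pi'$. Now let the compact subset increase to $K$. ∎

### A.5 Proof of Theorem 2

Let $f:K\to[0,M_0]$ be continuous, and put
$$G(x)^2=\int(f(z)-f(x))^2\,T(x,dz).$$
Then $\int G^2d\pi=2\mathcal E(f)$. The off-diagonal density of $T$ is continuous in $x$, so $G$ is lower semicontinuous by Fatou's lemma.

Take $x,y$ as in Lemma 11, and let $\alpha$ be $T_x\wedge T_y$ normalized to a probability. Then
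$$|f(x)-f(y)|\le\|f(x)-f\|_{L^2(\alpha)}+\|f(y)-f\|_{L^2(\alpha)}\le\sqrt{8e}\,(G(x)+G(y)).$$
So (3) holds with $H=5G+M_0\mathbf 1_U$. Proposition 5 gives, for an absolute constant $C\ge1$,
$$\operatorname{Var}_\pi f\le\frac{C\nu}h\big(\mathcal E(f)+e^{-k}M_0^2\big).\tag{8}$$
By approximation in $L^2(\pi)$, this weak Poincaré inequality holds for all measurable $f:K\to[0,M_0]$.

Let $f_n=d\mu_n/d\pi$. Reversibility gives $f_{n+1}=Tf_n$, so $0\le f_n\le M_0$. The lazy kernel has spectrum in $[0,1]$, and hence $\operatorname{Var}f_{n+1}\le\operatorname{Var}f_n-\mathcal E(f_n)$. Substituting (8) and iterating,
$$\chi^2(\mu_n\|\pi)\le M_0e^{-hn/(C\nu)}+\frac{C\nu}he^{-k}M_0^2 .$$
The second term is at most $\varepsilon^2/2$ when $C_0$ is large. The first is at most $\varepsilon^2/2$ once $n\ge(C\nu/h)\log(2M_0/\varepsilon^2)$. Both $\mathrm{TV}^2$ and $\mathrm{KL}$ are at most $\chi^2$. ∎

## Appendix B. Proof of the lower bounds

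### B.1 Overview of the proof

In each example, we find a function that varies by a constant under $\pi$ but has a small Dirichlet form. The following standard lemma converts this into a mixing bound.

**Lemma 13.** *Suppose that $\pi(A),\pi(B)\ge1/5$, and that $|f(x)-f(y)|\ge1$ for all $x\in A$ and $y\in B$. Then every reversible chain has $\tau_*\ge1/(100\,\mathcal E(f))$.*

*Proof.* We have $1-\lambda^n\le n(1-\lambda)$ on $[-1,1]$. By the spectral theorem, the stationary chain satisfies $\mathbb E(f(X_n)-f(X_0))^2\le2n\mathcal E(f)$. From the $5$-warm start $\pi(\cdot\mid A)$, it follows that $\mu_n(B)\le10n\mathcal E(f)$. The total variation distance is thus at least $1/5-10n\mathcal E(f)$. ∎

For line chains, Lemma 6 gives a bound in which the step length does not appear.

**Lemma 14.** *Let $P$ be an orthogonal projection, and let $f$ be a linear function with $|f|\le1$ on $K$. Suppose that, for each $x$ in a measurable set $E$, the vector $\zeta\sim\mathcal N(0,g(x)^{-1})$ satisfies:*

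- *$\operatorname{Var}f(\zeta)\le a$;*
- *$\operatorname{Var}\langle Px,P\zeta\rangle\le b$;*
- *the covariance of $P\zeta$ has at least $N\ge16$ eigenvalues that are at least $c>0$.*

*The numbers $a,b,c,N$ may depend on $x$, subject to $ab/(cN)^2\le\beta$. Then every line chain satisfies $\mathcal E(f)\lesssim\beta+\pi(E^c)$.*

*Proof.* Apply Lemma 6 with $S(x)=|Px|^2$. If $S(x+\ell\zeta)\le S(x)$, then
$$|\ell|\le\frac{2|\langle Px,P\zeta\rangle|}{|P\zeta|^2}.$$
Consequently,
$$\mathcal E(f)\le4\,\mathbb E\Big[\mathbf 1_E(X)\frac{f(\zeta)^2\langle PX,P\zeta\rangle^2}{|P\zeta|^4}\Big]+4\pi(E^c).$$
Fix $x\in E$. The variable $|P\zeta|^2$ stochastically dominates $c\chi_N^2$, so
$$\mathbb E|P\zeta|^{-8}\le\frac{c^{-4}}{(N-2)(N-4)(N-6)(N-8)}\lesssim(cN)^{-4}.$$
Hölder's inequality with exponents $(4,4,2)$ now bounds the conditional expectation by a constant times $ab/(cN)^2$. ∎

### B.2 Proof of Theorem 7

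Put $n=d-1$. Let $e_0$ be the $t$-direction and $e_1,\dots,e_n$ the $y$-directions. For $x=(t,y)\in K_p$, define
$$I(x)=\{i:0\le y_i\le1/2\}.$$
Exactly four inequalities in (4) involve $y_i$. Their normals are $\pm e_i$ and the two *oblique* normals $e_i\pm\eta e_0$.

**Lemma 15.** *For every $i$, one of these four inequalities has Lewis weight at least $1/4$. If $i\in I(x)$, both oblique inequalities have weight at least $1/5$.*

*Proof.* Let $B=W^{1/2-1/p}A_x$. The weights are the diagonal entries of the orthogonal projection onto the column space of $B$. This space contains the nonzero vector $Be_i$, which is supported on the four rows in question. Their weights therefore sum to at least $1$.

For the second claim, write $|a|_*^2=a^\top(B^\top B)^{-1}a$. The definition of the weights gives
$$w_j=(|a_j|_*/s_j)^p .$$
Since $w_j\le1$, the inequalities $\pm t<1$ imply $|e_0|_*\le1-|t|\le1$. Thus the $|\cdot|_*$-norms of the four normals differ by at most $2\eta$.

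Let $i\in I(x)$ and $s=1-y_i\in[1/2,1]$. All four slacks are at least $s-\eta$, and the oblique slacks are at most $s+2\eta$. By the first claim, one of the four normals has norm at least $4^{-1/p}(s-\eta)$. Using $4^{1/p}\le2$, we obtain for each oblique row
$$w_j^{1/p}\ge\frac{4^{-1/p}(s-\eta)-2\eta}{s+2\eta}\ge4^{-1/p}\,\frac{s-5\eta}{s+2\eta}\ge4^{-1/p}(1-14\eta).$$
Hence $w_j\ge\frac14(1-14p\eta)\ge\frac15$. ∎

Let $E=\{x:|I(x)|\ge n/8\}$. The polytope contains the part of the cube where $|t|<1-1/d$. Thus $\pi$ is at most twice the uniform measure on the cube, and Hoeffding's inequality gives $\pi(E^c)\le2e^{-n/32}$.

Fix $x\in E$. We check the hypotheses of Lemma 14 with $f=t$ and $Px=y$. We use the identity $\operatorname{Var}\langle a,\zeta\rangle=\sup_{v\ne0}\langle a,v\rangle^2/\|v\|_x^2$.

*The slow direction.* Keep only the oblique rows with $i\in I(x)$ in the lower bound of (5). For $v=(v_0,\dots,v_n)$, this gives
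$$\|v\|_x^2\ge\sum_{i\in I(x)}\frac{(v_i+\eta v_0)^2+(v_i-\eta v_0)^2}{5(1+2\eta)^2}\ge\frac{n\eta^2}{24}\,v_0^2 .\tag{9}$$
We may therefore take $a=24/(n\eta^2)$.

*The radial fluctuation.* Every slack is at most $3$. Keep one row of weight at least $1/4$ for each $i$, to get
$$\|v\|_x^2\ge\frac1{36}\sum_{i=1}^n(|v_i|-\eta|v_0|)_+^2 .$$
Together with (9), this yields
$$\sum_{i=1}^nv_i^2\le72\|v\|_x^2+2n\eta^2v_0^2\le120\|v\|_x^2 .$$
Since $|y|^2\le n$, we may take $b=120n$.

*The number of active directions.* Write $I=I(x)$. If $v$ is supported on $I$, the upper bound in (5) gives
$$\|v\|_x^2\le\frac{4\kappa|v|^2}{(1/2-\eta)^2}\le17\kappa|v|^2 .$$
By the Schur complement formula, $(g^{-1})_{II}\succeq(g_{II})^{-1}$. All eigenvalues of the latter matrix are at least $1/(17\kappa)$. By eigenvalue interlacing, we may take $c=1/(17\kappa)$ and $N=|I|\ge n/8$.

Lemma 14 now gives
$$\mathcal E(t)\lesssim\frac{\kappa^2}{\eta^2n^2}+e^{-n/32}\lesssim\frac{p^2\kappa^2}{d^2}.$$
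The sets $\{t\le-1/2\}$ and $\{t\ge1/2\}$ each have measure at least $\frac14-\frac1{2d}\ge\frac15$. Lemma 13 completes the proof. ∎

### B.3 Proof of Theorem 8

The function $-\log(1-|\cdot|^2)$ is a $1$-self-concordant barrier for a unit ball of any dimension. The stated barrier therefore has parameter $\nu$.

Put $s=1-|y|^2$. The Hessian is block diagonal. Its $t$-entry is at least $2(\nu-1)\ge\nu$, and its $y$-block is $\frac2sI+\frac4{s^2}yy^\top$. Lemma 14 applies with $E=K$, $f=t$, $Px=y$, and
$$a=1/\nu,\qquad b=s^2/4,\qquad c=s/2,\qquad N=d-2 .$$
Hence $\mathcal E(t)\lesssim1/(\nu d^2)$. Apply Lemma 13 to $\{t\le-1/2\}$ and $\{t\ge1/2\}$. ∎

### B.4 Proof of Theorem 9

*Part (a).* Write $\phi(x)=\Phi(|x|)$. At radius $\rho>0$, the Hessian has radial eigenvalue $\Phi''(\rho)$ and tangential eigenvalue $\Phi'(\rho)/\rho$. By (1), $\Phi''(\rho)\ge(1-\rho)^{-2}$. Since $\Phi'(0)=0$, we get $\Phi'(1-s)\ge1/s-1$.

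It follows that there are arbitrarily small $s_0>0$ with
$$\Phi'(1-s_0/4)\ge2\,\Phi'(1-s_0).\tag{10}$$
Otherwise, iteration would give $\Phi'(1-s)=O(s^{-1/2})$ as $s\to0$.

Take $\pi\propto e^{x_1/s_0}$. The density of $|X|$ is proportional to $\rho^{d-1}Z(\rho/s_0)$, where
$$Z(r)=\int_{S^{d-1}}e^{r\omega_1}d\omega\sim c_d\,r^{-(d-1)/2}e^r\qquad(r\to\infty).$$
Substitute $\rho=1-s_0v$. As $s_0\to0$ with $d$ fixed, the ratio $\rho^{d-1}Z(\rho/s_0)/Z(1/s_0)$ tends to $e^{-v}$ and is bounded by $C_de^{-v}$. So $(1-|X|)/s_0$ converges in law to a standard exponential variable.

We may therefore choose $s_0$ satisfying (10) such that both
$$A=\{1-|x|\le s_0/4\}\qquad\text{and}\qquad B=\{1-|x|\ge s_0\}$$
have measure at least $1/5$. Let $f(x)$ be $\Phi'(|x|)/\Phi'(1-s_0)$, clipped to the interval $[1,2]$. Then $f=2$ on $A$ and $f=1$ on $B$.

Apply Lemma 6 with $S(x)=|x|$. From a point of radius $\rho$, the proposal has radius $\rho'$ given by
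$$\rho'^2=\Big(\rho+\sqrt{h/\Phi''(\rho)}\,z_1\Big)^2+\frac{h\rho}{\Phi'(\rho)}|z_\perp|^2,$$
where $(z_1,z_\perp)\in\mathbb R\times\mathbb R^{d-1}$ is standard Gaussian. If $\rho'\le\rho$, then
$$\frac{\sqrt{h\Phi''(\rho)}}{\Phi'(\rho)}\le\frac{2|z_1|}{|z_\perp|^2},\qquad\rho-\rho'\le\sqrt{h/\Phi''(\rho)}\,|z_1| .$$
If also $\sqrt h|z_1|\le1/2$, then (1) gives $\Phi''\le4\Phi''(\rho)$ on $[\rho',\rho]$. Therefore
$$1-\frac{\Phi'(\rho')}{\Phi'(\rho)}\le\frac{4\sqrt{h\Phi''(\rho)}\,|z_1|}{\Phi'(\rho)}\le\frac{8z_1^2}{|z_\perp|^2}.$$
The clipped function $f$ changes by at most twice this relative decrease. It never changes by more than $1$. Hence
$$\mathcal E(f)\le256\,\mathbb E\frac{z_1^4}{|z_\perp|^4}+2e^{-1/(8h)}\le\frac{768}{(d-3)(d-5)}+\frac2{d^2}.$$
Lemma 13 proves (a).

*Part (b).* A move $\xi=\sqrt h\,\zeta$ that does not increase the norm satisfies $|\xi|^2\le-2\langle x,\xi\rangle$. Since the unit ellipsoid at $x$ lies in the ball, $(x^\top g(x)^{-1}x)^{1/2}\le1-|x|$. Summing Lemma 6 over the coordinates gives
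$$\sum_{i=1}^d\mathcal E(x_i)\le2\,\mathbb E\langle X,\xi\rangle_-\le\sqrt h\;\mathbb E(1-|X|)=\frac{\sqrt h}{d+1}.$$
So some $f=\sqrt d\,x_i$ has $\mathcal E(f)\le\sqrt h/d$. The law of $f$ tends to the standard Gaussian as $d\to\infty$. Thus $\{f\le-1/2\}$ and $\{f\ge1/2\}$ each have measure at least $1/5$ for large $d$. Lemma 13 proves (b). ∎

## Appendix C. Calculations for the cube

*Proof of Theorem 1.* The metric is diagonal, with entries $(1-x_i)^{-2}+(1+x_i)^{-2}$. Each entry is at least $2$, and it is at most $5$ when $|x_i|\le1/2$.

Let $E$ be the set of points with at least $d/4$ such coordinates. Hoeffding's inequality gives $\pi(E^c)\le e^{-d/8}$. Lemma 14 applies with $P=I$, $f=x_1$, and
$$(a,b,c,N)=(1/2,\ d/2,\ 1/5,\ \lceil d/4\rceil).$$
It gives $\mathcal E(x_1)\lesssim1/d$. Apply Lemma 13 to $\{x_1\le-1/2\}$ and $\{x_1\ge1/2\}$. ∎
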